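\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\bX}{\mathbf X}\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\vB}{\mathcal B}\newcommand{\vF}{\mathcal F}
\newcommand{\vH}{\mathcal H}\newcommand{\vK}{\mathcal K}
\newcommand{\vM}{\mathcal M}\newcommand{\vP}{\mathcal P}
\newcommand{\vS}{\mathcal S}\newcommand{\vT}{\mathcal T}
\newcommand{\e}{\mathrm e}\renewcommand{\i}{\mathrm i}
\newcommand{\pp}{\mathrm{pp}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator*{\slim}{s-lim}
\renewcommand{\Re}{\operatorname{Re}}
\DeclarePairedDelimiter\inp\langle\rangle
\newcommand\Step[1]{\par\smallskip\noindent\textbf{#1}.\enspace}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
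\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\title[Completeness for time-periodic $N$-body systems]{Asymptotic
completeness for long-range time-periodic $N$-body Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove asymptotic completeness for any number of particles in dimension
$d\ge3$ with smooth time-periodic pair-potentials decaying like $|x|^{-\mu}$,
$\mu>\sqrt3-1$. We also prove it for particles of arbitrary masses and
charges, interacting by the singular Coulomb potential, in a smooth periodic
electric field of mean zero. There is no smallness or spectral assumption.
The main step does not use periodicity: for $\mu>1/2$ every state has a finite
asymptotic velocity. We show this by removing from the dynamics a small part in
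which an emitted fragment is aimed at another part of the system, and by
analysing the classical paths that remain.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A periodically driven system of particles has no conserved energy. A cluster
can absorb energy and break up, a fragment can be captured by another cluster,
and this might be repeated forever at increasing speeds. This possibility has
been the obstacle to asymptotic completeness for three or more particles. We
exclude it and obtain the time-periodic counterpart of Derezi\'nski's theorem.

\subsection{The time-independent model}
For particles of masses $m_1,\dots,m_N$ in $\R^d$ let
\[
\bX=\Big\{x\in(\R^d)^N\Bigm|\sum m_jx_j=0\Big\},\qquad
x\cdot x'=\sum m_jx_j\cdot x_j',\qquad x_{ij}=x_i-x_j .
\]
With this inner product $p=-\i\nabla$ is the vector of velocities, and the
Hamiltonian on $\vH=L^2(\bX)$ is $\frac12p^2+\sum_{i<j}V_{ij}(x_{ij})$.
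Asymptotic completeness says that every state orthogonal to the bound states
splits into bound clusters moving apart. It was proved for short-range
potentials in \cite{SS}, see also \cite{Gr,Yaf}, and for decay $|x|^{-\mu}$
with $\mu>\sqrt3-1$ in \cite{De}. All these proofs use conservation of energy.

\subsection{A physical time-dependent model and its reduction}
Let $d=3$, give the particles charges $q_j$, and apply a smooth electric field
$E(t)$ of period one and mean zero. After removal of the centre of mass the
Hamiltonian is
\begin{equation}\label{phys}
\tfrac12p^2-\mathcal E(t)\cdot x+\sum_{i<j}\frac{q_iq_j}{|x_{ij}|},\qquad
\mathcal E_j=\Big(\frac{q_j}{m_j}-\frac{\sum q_i}{\sum m_i}\Big)E .
\end{equation}
Let $\beta$ be the periodic solution of $\ddot\beta=\mathcal E$ with mean
zero. The unitary map
\begin{equation}\label{gal}
\psi(x)\mapsto
\exp\Big(\i\dot\beta\cdot x-\tfrac\i2\int_0^t|\dot\beta|^2\Big)\psi(x-\beta)
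\end{equation}
takes solutions for $\frac12p^2+\sum q_iq_j|x_{ij}+\beta_{ij}(t)|^{-1}$ to
solutions for \eqref{phys}.

\subsection{Results for the physical model}
By Theorem~\ref{thm:AC} and \eqref{gal}, the model \eqref{phys} is
asymptotically complete for all $N$, all masses and charges, and all such
fields. Thus each solution is, for large times, a superposition of Floquet
bound states of the whole system and of Floquet-bound clusters whose centres
move freely in the field, up to a Dollard phase.

The idea is that a fragment leaves a small source in an uncertain direction,
and so is unlikely to hit anything later. For long-range forces this is not
enough by itself. Slow processes in other clusters can steer a target towards
the fragment, and such processes occur on all scales. We proceed as follows.
\begin{enumerate}[1)]
\item Up to time $T$ the speeds of clusters are at most $T^\epsilon$, with
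errors $O(T^{-\infty})$.
\item On many scales we remove from outgoing waves the part that is aimed at
another part of the system, and we do the same in reversed time. By the
uncertainty principle this changes the solution by a negative power of $T$.
\item A transition amplitude that is not $O(T^{-\infty})$ is realized by an
approximate classical path. After the modification these paths never aim. We
deduce that they have boundedly many fast collisions and that, for localized
initial data, particles which have separated stay apart.
\item We combine these statements over the times $2^{2^n}$.
\end{enumerate}

\subsection{Related literature and organization of the paper}
For $N=2$ completeness is due to Yajima \cite{Yaj1} and, in the long-range
case, to Kitada and Yajima \cite{KiY}. For $N=3$ it was proved under strong
decay and further assumptions in \cite{Ko,Na}; see \cite{Ad2} for Mourre
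estimates. For general $N$, Yajima \cite{Yaj2} treats small short-range
potentials. Fields of nonzero mean lead to a different problem, solved in
\cite{Ad1}. The spectral theory for general $N$, including Coulomb
singularities, is due to M{\o}ller and Skibsted \cite{MS}.

Our starting point is \cite{Sk}. There Skibsted shows, for short-range
potentials, that the wave operators span exactly the scattering states of
finite asymptotic energy. He states completeness as a conjecture and identifies
an upper bound on the velocity as the missing ingredient.

Several of our tools come from elsewhere. Growth bounds $t^\epsilon$ for $N=2$
are due to Bourgain \cite{Bo}; see also \cite{So}. Our proof of such a bound
uses Howland's extended space \cite{Ho} and a Feshbach-type elimination of
virtual states. The paths are in the spirit of Vasy's broken bicharacteristics
\cite{Va}. The last two sections adapt \cite{De,DG}. As in \cite{Sk}, they use
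bounded and rescaled functions of Yafaev's observables in place of energy
cutoffs.

Section~\ref{s:res} states the results, and Section~\ref{s:graf} recalls two
constructions. Step 1) is Section~\ref{s:loc}, steps 2) and 3) are
Sections~\ref{s:mod} and \ref{s:paths}, and step 4) is Section~\ref{s:max}.
Sections~\ref{s:vel} and \ref{s:AC} complete the proofs.

\section{$N$-body Hamiltonians, notation and results}\label{s:res}

\subsection{Long-range $N$-body Hamiltonians}
Throughout $d\ge3$. For cluster decompositions, $a\le c$ means that $a$ refines
$c$. The projection $\pi_a$ replaces each $x_i$ by the centre of mass of its
cluster. We put $\pi^a=1-\pi_a$, $x_a=\pi_ax\in\bX_a$ and
$x^a=\pi^ax\in\bX^a$. A set $S$ of particles, in particular a pair $b$, is
identified with the decomposition whose only non-trivial cluster is $S$. We call
$c$ \emph{$D$-separated} at $x$ if $|x_{ij}|\ge D$ for all $i,j$ in different
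clusters.

\begin{cond}\label{cond}
The Hamiltonian is
\[
H(t)=\tfrac12p^2+\sum_{i<j}\big(V_{ij}(t,x_{ij})+W_{ij}(x_{ij}+\beta_{ij}(t))\big),
\]
where the potentials are real and, for some $\mu>0$ and all $k,\alpha$:
\begin{enumerate}[(1)]
\item $|\partial_t^k\partial_y^\alpha V_{ij}(t,y)|\le
C_{k\alpha}\inp y^{-\mu-|\alpha|}$;
\item $W_{ij}$ has compact support and
$|\partial^\alpha W_{ij}(y)|\le C_\alpha|y|^{-1-|\alpha|}$;
\item $\beta\colon\R\to\bX$ is smooth and bounded with all its derivatives.
\end{enumerate}
\end{cond}

\begin{cond}\label{cond2}
The functions $V_{ij}$ and $\beta$ have period one in $t$. Either all $W_{ij}$
vanish, or all $V_{ij}$ have the form $V_{ij}^0(y+\beta_{ij}(t))$.
\end{cond}

The second alternative is the reduced AC-Stark model. In the variable
$x+\beta(t)$ the generator is a smooth family with domain $H^2(\bX)$. So there
is a unitary propagator $U(t,s)$, and it is uniformly bounded on $H^2$ for
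$|t-s|\le2$. We write $U(t)=U(t,0)$ and $\psi(t)=U(t)\psi$.

Let $H^a(t)$ and $U^a(t)$ be the Hamiltonian and propagator on $L^2(\bX^a)$
containing only the pairs $b\le a$. In the periodic case $\vH^a_\pp$ is the
pure point subspace of $U^a(1)$, and $\vH_\pp$ is that of $U(1)$. We use the
following result once, at the end of the paper.

\begin{thm}[\cite{MS}]\label{thm:MS}
Assume Conditions~\ref{cond} and \ref{cond2}, and let
$\vP_{\rm per}=-\i\partial_t+H(t)$ on $L^2(\R/\Z;\vH)$. The thresholds and
eigenvalues of $\vP_{\rm per}$ form a closed countable set. For a compact
interval $I$ disjoint from it and $s>1/2$,
\[
\sup_{\Re z\in I,\ z\notin\R}
\|\inp x^{-s}(\vP_{\rm per}-z)^{-1}\inp x^{-s}\|<\infty .
\]
\end{thm}

\subsubsection{General notation}
We write $\one(\cdots)$ for spectral projections,
$\inp A_u=\inp{u,Au}$ and $\bD=\partial_t+\i[H(t),\cdot\,]$. We fix a smooth
decreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$,
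and put $\chi_+=1-\chi$. We choose it so that $\chi$, $\chi_+$ and $\chi_+'$
have smooth square roots. Large and small positive constants are denoted by $C$
and $c_0$.

A \emph{functional} is a map $f(x)=\sum f_ix_i\in\R^d$ with $f_i\in\R$ and
$\sum f_i=0$. We put $\rho_f(x)=|x^S|$, where $S=\{i\mid f_i\ne0\}$. Let $\vF$
be the countable set of functionals obtained by composing some
$x\mapsto x_{ij}$ with finitely many projections $\pi_a$.

\subsection{Results}

\begin{thm}\label{thm:vel}
Assume Condition~\ref{cond} with $\mu>1/2$. There are commuting families
$v^\pm$ of densely defined self-adjoint operators such that
\[
g(v^\pm)=\slim_{t\to\pm\infty}U(t)^*g(x/t)U(t)\qquad\text{for all }g\in C_0(\bX).
\]
In particular $\lim_{R\to\infty}\limsup_{|t|\to\infty}
\|\one(|x|>R|t|)\psi(t)\|=0$ for every $\psi\in\vH$.
\end{thm}

Let $I_a(t,x)$ be the sum of the $V_{ij}(t,x_{ij})$ over the pairs
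$b\not\le a$, and define the Dollard phase
$S_a(t,\xi)=\frac t2\xi^2+\int_0^tI_a(s,s\xi)\,ds$ for $\xi\in\bX_a$.

\begin{thm}\label{thm:AC}
Assume Conditions~\ref{cond} and \ref{cond2} with $\mu>\sqrt3-1$. For every $a$
with at least two clusters the wave operators
\[
\Omega_a^\pm=\slim_{t\to\pm\infty}
U(t)^*\big(U^a(t)\otimes\e^{-\i S_a(t,p_a)}\big)
\]
exist on $\vH^a_\pp\otimes L^2(\bX_a)$. For each sign their ranges are
orthogonal, and
\[
\bigoplus_a\ran\Omega_a^\pm=\vH_\pp^\perp .
\]
\end{thm}

\begin{remarks}
\begin{enumerate}[i)]
\item It follows that $\lim_{E\to\infty}\sup_t\|\one(p^2>E)\psi(t)\|=0$ for all
$\psi$. In the terms of \cite{Sk}, the finite energy subspace is
$\vH_\pp^\perp$ and the increasing energy subspace is zero.
\item For $\mu>1$ the integral in $S_a$ converges for almost every $\xi$ and can
be dropped. So the conjecture of \cite{Sk} holds for the potentials considered
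here.
\item We do not treat $d\le2$, nor the potentials of class $C^2$ and the general
collision planes allowed in \cite{Sk}.
\end{enumerate}
\end{remarks}

By time reversal it suffices to consider $t\to+\infty$.

\section{Graf's and Yafaev's constructions}\label{s:graf}

A function $g$ on $\bX$ is \emph{adapted} if there is $\epsilon_0>0$ such that
$g(x)=g(x_c)$ for all $c$ and all $x$ with $|x^c|<\epsilon_0$. A \emph{Yafaev
function} is a smooth convex adapted function which, outside a compact set, is a
constant plus a positive function homogeneous of degree one.

\begin{lemma}[\cite{Gr}, \cite{Yaf}; see also \cite{DG,Sk}]\label{l:GY}
\begin{enumerate}[(i)]
\item For each $\epsilon>0$ there is a smooth convex adapted $q$ with
$|\nabla q(x)-x|\le\epsilon$ and $q''\ge\sum_cj_c\pi_c$. Here $j_c\ge0$,
$\sum j_c=1$, and $|x^c|\le\epsilon$ on $\supp j_c$.
\item On $\bX$, and on each $\bX^a\neq\{0\}$, there is a Yafaev function
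$r\ge\max(1,|x|)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:adapt}
Adapted functions in $C_c^\infty(\bX)$ are dense in $C_0(\bX)$, and smooth
cutoff functions can be chosen adapted. For each real adapted
$g\in C_c^\infty(\bX)$ there is a Yafaev function $r$ with
$\pm g''+\nabla g\otimes\nabla g\le Cr''$.
\end{lemma}
\begin{proof}
For the first part compose with $\nabla q$. For small $\epsilon$ the function
$q$ satisfies the inequality, because $g$ is locally independent of $x^c$ on
$\supp j_c$. Take any Yafaev function $r_0$ and $s>\sup_{\supp g}r_0$, and put
$r_1=C(r_0-s)$ with $C$ large. Then $r_1\le q-1$ near $\supp g$, and
$r_1\ge q+1$ where $s+1\le r_0\le s+2$. Let $r$ be a smoothed maximum of $q$ and
$r_1$ on $\{r_0\le s+2\}$, and $r=r_1$ elsewhere.
\end{proof}

\section{Preliminary localization results}\label{s:loc}

In Sections~\ref{s:loc}--\ref{s:max} we assume Condition~\ref{cond} with
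$1/2<\mu\le3/4$, which is no loss, and we use $x+\beta(t)$ as position variable.
Then
\[
H(t)=\tfrac12p^2+A(t)\cdot p+\sum_bV_b(t,x^b)+\sum_bW_b(x^b),\qquad A=\dot\beta .
\]
On $\vK=L^2(\R\times\bX)$ let $D_t=-\i\partial_t$, $\vP=D_t+H(t)$ and
$\vP_0=D_t+\frac12p^2$. Near a Coulomb singularity the momentum distribution
decays only like a power. We therefore measure energy by $D_t$.

\subsection{Bound in the high energy region}

\begin{prop}\label{p:freq}
There is $C$ such that for all $n$ and all $T,K\ge1$,
\[
\|\one(|D_t|\ge K^2)(\vP\mp\i/T)^{-1}\one(|D_t|\le K^2/16)\|\le C_nT^CK^{-n}.
\]
\end{prop}
\begin{proof}
\Step{I} We treat the upper sign. Let $u=(\vP-\i/T)^{-1}u_0$, where $u_0$ is a
unit vector with $|D_t|\le K^2/16$. By dyadic summation it suffices to bound
$\one(K^2\le|D_t|\le4K^2)u$.

By convolution we make the Fourier transforms of $A$ and $V_b$, in $t$ and $x$,
supported in a ball of radius $K^{1/4}$. This preserves their symbol bounds and
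changes them by $O(K^{-\infty})$. Let $Z$ be the resulting version of
$H(t)-\frac12p^2$. In the band $K^2/4\le|D_t|\le16K^2$ we have
$(\vP_0-\i/T)u=-Zu+\inp pO(TK^{-\infty})$. By Hardy's inequality this gives
$\|\inp pu\|\le(TK)^C$ in the band. Every operator below changes $D_t$ by
$O(K^{1/4})$, and all norms refer to the band.

Put $\Theta=\chi(|\vP_0|/K^{3/2})$, $G=(1-\Theta^2)/\vP_0$ and
$Q=(\vP_0^2+K^3)^{1/4}$. Up to constants,
\begin{equation}\label{factors}
\begin{gathered}
\|\Theta Q\|^2\le K^{3/2},\qquad\|QGQ\|\le1,\qquad
\|Q^{-1}A\cdot p\,Q^{-1}\|\le K^{-1/2},\\
\|Q^{-1}V_bQ^{-1}\|\le K^{-3/2},\qquad\|Q^{-1}W_bQ^{-1}\|\le K^{-2/3}.
\end{gathered}
\end{equation}
For the last bound we use
$\int\||y|^{-1}\e^{\i t\Delta}\varphi\|^2dt\le C\|\varphi\|^2$ on $\R^d$
\cite{KaY}. It shows that $|x^b|^{-1}\inp{\vP_0}^{-s}$ is bounded for $s>1/2$,
and by interpolation so is $|x^b|^{-1/2}\inp{\vP_0}^{-s/2}$. Each $p$-derivative
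of the symbols of $\Theta$, $G$ and $Q^{\pm1}$ gains a factor $K^{-1/2}$. Hence
\eqref{factors} survives conjugation by weights $\inp{\pi x}^s$, for any
orthogonal projection $\pi$.

Let $v=\Theta u$. Then $u=\Theta v-(1-\Theta^2)(\vP_0-\i/T)^{-1}Zu$, up to the
error above. Iterating $n$ times and then dropping $\i/T$ in the denominators,
we get
\begin{equation}\label{fesh}
(\vP_0-\i/T)v=-\sum_DDv+O(T^{-1}K^{-1})v+O(T^CK^{C-n/2}).
\end{equation}
Here $D$ runs through the products $\pm\Theta Z_1GZ_2\cdots GZ_l\Theta$ with
$l\le n$, each $Z_i$ being $A\cdot p$, some $V_b$ or some $W_b$. Their sum is
symmetric. Because of the factors $\Theta$, all operators on the right change
$|p|/K$ by $o(1)$.

\Step{II} Let $\Omega=\{1<|\xi|<4\}\subset\bX$. Consider the assertion
\begin{equation}\label{Bnu}
K\|\inp{e\cdot x}^{-3/4}\phi(p/K)v\|^2+T^{-1}\|\phi(p/K)v\|^2=O(T^CK^{-\nu})
\end{equation}
for all $\phi\in C_c^\infty(\Omega)$ and unit vectors $e$ with $e\cdot\xi>0$ on
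$\supp\phi$. It is trivial for $\nu=-1$. We show that $\nu$ can be increased by
$1/6$. The proposition then follows from the expansion of $u$ in terms of $v$.
By a partition of unity, \eqref{Bnu} also holds with the weight
$\inp{x^a}^{-3/4}$ whenever $\xi^a\ne0$ on $\supp\phi$.

Enlarging $\phi$, we may take it real and adapted. Choose
$w(s)\simeq\inp s^{-3/4}$ with Fourier transform supported in $[-1,1]$. Put
$\Gamma=1+\int_{e\cdot x}^\infty w^2$ and $\Phi=\phi(p/K)\Gamma\phi(p/K)$. We
have $\i[\vP_0,\Gamma]=-w\,(e\cdot p)\,w$, and $e\cdot p\ge c_0K$ on $w\phi v$.
Pair \eqref{fesh} with $\Phi v$ and take imaginary parts. This bounds the left
side of \eqref{Bnu} by $C\sum_D|\inp{[D,\Phi]}_v|+O(T^CK^{-\nu-1})$.

Fix $D$, and let $a$ be the finest decomposition containing all pairs $b$ for
which $W_b$ occurs in $D$. Then $D$ changes $p_a$ and $D_t$ by $O(K^{1/4})$, and
so it changes $|p^a|/K$ by $o(1)$. We split $v$ smoothly according to the size
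of $|p^a|/K$.

Suppose $|p^a|\ge\epsilon K$. The $W_b$ have compact support, so
\eqref{factors} gives $\|\inp{x^a}^{3/4}D\inp{x^a}^{3/4}\|\le CK^{5/6}$. Thus
$D\Phi$ and $\Phi D$ each contribute $O(T^CK^{-\nu-1/6})$.

Suppose $|p^a|\le2\epsilon K$. For small $\epsilon$ we can replace $\phi(p/K)$ by
$\phi_a=\phi(p_a/K)$. In $[D,\Gamma]$ the commutator falls on $\Theta$, $G$ or
$A\cdot p$. Hence
$\|\inp{e\cdot x}^{3/4}[D,\Gamma]\inp{e\cdot x}^{3/4}\|\le CK^{1/2}$, and this
term contributes $O(T^CK^{-\nu-1/2})$. In $[D,\phi_a]$ the commutator falls on a
$V_b$ with $b\not\le a$. Since $1+\mu>3/2$, the result remains bounded when
multiplied by $\inp{x^b}^{3/4}$ on both sides. Since $\phi$ is adapted, it
vanishes unless $|(p_a)^b|\ge c_0K$, with $c_0$ independent of $\epsilon$. For
small $\epsilon$ we then have $|p^b|\ge c_0K/2$ on both sides, and the term
contributes $O(T^CK^{-\nu-1})$.
\end{proof}

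Fix a real $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta^2=1$, and put
$\zeta_t=\zeta(\cdot-t)$. Then $\iota_t\psi=\zeta_tU(\cdot)\psi$ defines an
isometry $\vH\to\vK$, and
\begin{equation}\label{iota}
\iota_{t'}\iota_t^*=\sum_\pm\mp\i\,\zeta_{t'}\e^{\pm(\cdot-t)/T}
(\vP\mp\i/T)^{-1}\e^{\mp(\cdot-t)/T}\zeta_t .
\end{equation}

\begin{cor}\label{c:H2}
For every $\epsilon>0$,
$\|U(t',t)\|_{H^2\to H^2}\le C_\epsilon\inp{t'-t}^\epsilon$.
\end{cor}
\begin{proof}
By the equation, $\|\inp{D_t}\iota_t\psi\|\simeq\|\psi(t)\|_{H^2}$. With
$T=\inp{t'-t}$, Proposition~\ref{p:freq} and \eqref{iota} give
\[
\|\one(|D_t|\ge64K^2)\iota_{t'}\psi\|\le
\|\one(|D_t|\ge K^2)\iota_t\psi\|+C_nT^CK^{-n}\|\psi\|.
\]
Square this and integrate against $K^3dK$ over $K\ge T^\epsilon$.
\end{proof}

\subsection{Motion of separated clusters}
From now on $T$ is large, and \emph{negligible} means $O(T^{-\infty})$. For a
bounded family of vectors $u$ we say that \emph{$B=O(r)$ on $u$} if
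$\one(|B|\ge T^\epsilon r)u$ is negligible for every $\epsilon>0$. We use freely
that a smooth function of $x$ varying on a scale $r$ changes $p$ by $O(1/r)$ in
this sense, and conversely. All statements are uniform in the parameters.

\begin{lemma}\label{l:prop}
Let $T^{\epsilon_0}\le K\le T$, $\tau=|t'-t|+1\le2T$ and
$u'=\iota_{t'}\iota_t^*u$. Suppose $D_t=O(K^2)$ on $u$.
\begin{enumerate}[(i)]
\item $D_t=O(K^2)$ on $u'$.
\item If $f(x)-x_0=O(r)$ on $u$, then $f(x)-x_0=O(r+K\tau)$ on $u'$.
\item If $\phi(x)$ is bounded with all derivatives and $c$ is $K$-separated on
$\supp\phi$, then $p_c=O(K)$ on $\phi u'$.
\item Suppose {\rm(ii)} shows that $c$ is $D$-separated at all intermediate
times, with $D\ge K\tau$. Let $f=f\pi_c$ and $D^{-\mu}\le s\le1$. If
$f(p)-v_0=O(s)$ on $u$, the same holds on $u'$. If also $f(x)-x_0=O(r)$ on $u$,
then on $u'$
\[
f(x)-x_0-(t'-t)v_0=O(r+\tau s+1/s+|v_0|).
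\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{iota}, and it holds for any cutoff in place of
$\zeta_{t'}$. Put $K'=T^\epsilon K$.

(ii) We may assume that $u$ is supported where $|D_t|\le K'^2$ and
$e\cdot x\le r$. Let $u_+$ be the vector produced by the resolvent
$(\vP-\i/T)^{-1}$ in \eqref{iota}; the other term is similar. With $t''$ the time
variable, put
\[
\sigma=e\cdot x-r-C_1K'(t''-t+2),\qquad w=\e^{-\inp\sigma},\qquad
\Gamma=\int_{-\infty}^\sigma w^2 .
\]
Both weights are negligible on the source. Up to negligible terms,
\[
2T^{-1}\inp\Gamma_{u_+}=\inp{\i[\vP,\Gamma]}_{u_+}
=\inp{e\cdot p+e\cdot A-C_1K'}_{wu_+}
\]
and $\inp\vP_{wu_+}=\frac12\|\,|\nabla w|u_+\|^2$. By
Proposition~\ref{p:freq}, the second identity gives
$\|pwu_+\|\le CK'\|wu_+\|$ up to a negligible term, with $C$ independent of
$C_1$. For large $C_1$ the first identity shows that $\inp\Gamma_{u_+}$ is
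negligible.

(iii) Let $u_1=\chi_+(|p_c|/K')\phi u'$, and let $\vP'$ be $\vP$ without the
intercluster $W_b$. By (i), $\inp{\vP'}_{u_1}\ge c_0\|\inp pu_1\|^2$ up to a
negligible term. Also $\vP'u_1$ is a sum of commutators with the three cutoffs,
so $\|\inp p^{-1}\vP'u_1\|\le C\|u_2\|$ up to a negligible term, where $u_2$ has
the same form as $u_1$ with wider cutoffs. Hence $\|u_1\|\le C\|u_2\|/K'$ up to a
negligible term. Now iterate.

(iv) By Duhamel's formula we may replace the intercluster potential by a smooth
$I$ with $\partial^\alpha I=O(D^{-\mu-|\alpha|})$. The operators
\[
(f(p)-v_0)/s,\qquad
\big(f(x-\beta(t''))-x_0-(t''-t)f(p)\big)/(r+\tau s+1/s+|v_0|)
\]
are conserved when $I=0$, and all their iterated commutators with $I$ are
$O(1/D)$. By Gronwall's inequality, every polynomial weight in either of them
propagates boundedly for times up to $D$.
\end{proof}

\section{A modified dynamics and its paths}\label{s:mod}

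\subsection{Scales and labels}
Put $\delta=(\mu-\frac12)/10$ and $\gamma=\delta/10$. Let $T$ be a power of $2$,
and let $\Delta_j$ be the largest power of $2$ not exceeding $T^{(1-\gamma)^j}$.
Then $\Delta_0=T$ and, for large $T$, $\Delta_{j-1}/\Delta_j\le\Delta_j^{2\gamma}$.

A \emph{type} is a quadruple $(f,S,g,\pm)$. Here $g$ is a decomposition, $S$ is a
union of its clusters, and $f\in\vF$ satisfies $f=f\pi_g$ and $f\pi^S\ne0$. It
describes a break-up $(+)$ or a formation $(-)$ of $S$ whose fragments are
clusters of $g$. We put
\[
y=f(x^S),\qquad\eta=f(p^S).
\]
Up to a constant factor these are position and momentum on a tensor factor
$L^2(\R^d)$ of $\vH$, and $f(p)-\eta$ commutes with both.

Choose $0=j_0<j_1<j_2<\cdots$ with $(1-\gamma)^{j_{k+1}-j_k}\le1/100$. Assign a
type to each $k\geq1$ so that every type occurs infinitely often. Define
\begin{gather*}
\Lambda=T^{\kappa_k},\qquad\Delta=\Delta_{j_k},\qquad R=\Lambda^3\Delta,\qquad
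h=R^{4/5},\\
G_1=R^{\frac12+\delta},\quad\theta_1=R^{-\frac12-2\delta},\quad
G_2=R^{\frac12+3\delta},\quad\theta_2=R^{-\frac12-4\delta},
\end{gather*}
with an index $k$ added when needed. We take $\kappa_k>0$ so small that
\begin{equation}\label{kappa}
\Lambda^{5C_k+100}\le\Delta^{\gamma/10},
\end{equation}
where $C_k$ is the exponent in Lemma~\ref{l:count}, which depends only on $j_k$.

Now fix $J$. We use only the scales with $j\le J$ and $j_k\le J$, and all times
lie in $\Delta_J\Z\cap[0,T]$. Put $\lambda=T^\epsilon$. The cutoffs $K$ below are
powers of $\lambda$ not exceeding $\lambda^{3J+20}$. We let $\omega_0$ be a
sufficiently high power of $\lambda$, depending only on $J$, and
$\omega=\omega_0^6$. Finally $\epsilon=\epsilon(J)$ is so small that
$\omega^{10}\le\Lambda_k$ for all $k$ used and $\omega\le\Delta_J^{1/1000}$. The
results of this section hold for $T$ large, depending on $J$.

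We now define a measurement in phase space. For each $k$ take a \emph{switch}
$\sigma_{\rm in}^2+\sigma_{\rm out}^2=1$ made of smooth functions of $x^S$ varying
on the scale $h$, such that
\[
\sigma_{\rm in}=1\text{ if }|y|\le R-h\text{ and }|x^S|\le\Lambda R,\qquad
\sigma_{\rm in}=0\text{ if }|y|\ge R+h\text{ or }|x^S|\ge2\Lambda R .
\]
Given a choice of ``in'' or ``out'' for every $k$, put
\[
\ell(r)=\max\Big\{\inp r^{1/2},\ \max_{k\text{ out}}
\min\big(rR_k^{-1/4},R_k^{\frac12+6\delta}\big)\Big\}\le\inp r^{3/4}.
\]
Take a quadratic partition of unity on $\R^d$ whose members at distance $r$ from
the origin have width $\ell(r)$ and vary on that scale. Multiply the chosen
switch functions by one member, evaluated at $x_{ij}$, for each pair. These
products form a quadratic partition of unity on $\bX$. So positions are measured
accurately for $|y|<R$, and velocities more accurately for $|y|>R$.

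For each nonzero product $\phi$ pick $x\in\supp\phi$, and let $c$ be obtained by
joining the particles with $|x_{ij}|\le K$. Divide $\bX_c$ into cubes of side
$1/T$. A \emph{label} $z$ consists of $\phi$ and a cube with centre $v$, where
$|x|\le K^2T$ and $|v|\le K$. We call $x$ and $v$ its position and velocity.
There are at most $T^C$ labels. Put
\[
L_{t,z}=\one(p_c\in\text{cube})\,\phi(x)\,\one(|D_t|\le K^2)\,\iota_t,\qquad
L_t=(L_{t,z})_z .
\]
Then $\|L_t\|\le1$.

Call $\psi$ \emph{$K$-tame} if $D_t=O(K^2)$ and $x=O(K^2T)$ on $\iota_t\psi$. By
Lemma~\ref{l:prop} this does not depend on $t$, the range of $L_t^*$ is
$K$-tame, and
\begin{equation}\label{resol}
L_t^*L_t\psi-\psi\text{ is negligible if $\psi$ is $K/\lambda$-tame.}
\end{equation}

\subsection{The modification}
Let $k$ have type $(f,S,g,+)$. We first resolve the direction of $f(x)$. With
$\sum_{\nu\in\Z^d}\varphi(\cdot-\nu)^2=1$ and $\varphi\in C_c^\infty$, put
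\[
\varphi_\nu=\chi_+(\rho_f/R^{10})^{1/2}\varphi(R^2f(x)/\rho_f-\nu),\qquad
\varphi_*=\chi(\rho_f/R^{10})^{1/2}.
\]
Let $n_\nu=\nu/|\nu|$, and let $n_0,n_*$ be any unit vectors. Write
$\Delta_{\rm sph}$ for the spherical Laplacian in $y$, and put $R^{(1)}=R-4h$,
$R^{(2)}=R+4h$. For $i=1,2$ define
\begin{align*}
\Xi&=\chi\big(|x^S|/(\Lambda R)\big)\prod_{\{l,m\}\not\le g}\chi_+(\Lambda|x_{lm}|/R),&
E_i&=\chi(-\Delta_{\rm sph}/G_i^2),\\
\Xi_i&=\chi\Big(\frac{|y|-R^{(i)}}h\Big)\chi\Big(\frac{R^{(i)}-|y+\Delta\eta|}h\Big),&
F_{i\nu}&=\chi\big(|n_\nu\wedge f(p)|/\theta_i\big)\chi_+(\Lambda|\eta|),
\end{align*}
and
\[
Y_i=\sum_\nu\varphi_\nu F_{i\nu}E_i\varphi_\nu\,\Xi_i\,\Xi ,
\]
where the sum includes $\nu=*$. Thus $\Xi_i$ selects waves about to cross
$|y|=R^{(i)}$, $E_i$ selects those coming from a small source, and $F_{i\nu}$
selects those with $f(p)$ parallel to $f(x)$. We need two radii because a wave
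may lie in the transition region of one of the $\Xi_i$.

Let $B=\chi_+(4\Lambda|\eta|)\Xi'$, where $\Xi'$ is $\Xi$ with $4\Lambda$ in place
of $\Lambda$. Put
\[
\vM_k=(1-Y_2)(1-Y_1)(1-\varepsilon_kB^*B),\qquad\varepsilon_k=R^{-\delta/3}.
\]
For the sign $-$, replace $\Delta$ by $-\Delta$ in $\Xi_i$ and take the adjoint.

\begin{lemma}\label{l:small}
Up to negligible errors, $\|\vM_k\|\le1$ and $1-\vM_k=B^*O(\varepsilon_k)B$.
\end{lemma}
\begin{proof}
Take the Fourier transform and fix $f(p)-\eta$. Since $d\ge3$, some unit vector
$e$ is orthogonal to both $f(p)-\eta$ and $n_\nu$. On $\supp F_{i\nu}$ we have
$|e\cdot\eta|/|\eta|\le2\Lambda\theta_i$, which is a band on the sphere. The
integral of $|u|^2$ over this band is at most $C\Lambda\theta_i\|u\|\|u\|_{H^1}$.
Hence
\[
\|Y_i\|^2\le\sup_\nu\|F_{i\nu}E_i\|^2\le C\Lambda\theta_iG_i=C\Lambda R^{-\delta}.
\]
By the supports of the cutoffs, $Y_i=B^*BY_iB^*B$ up to a negligible error. So
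$\vM_k=1-B^*(\varepsilon_k+Y')B$ with $\|Y'\|\le\varepsilon_k/2$, and this is a
contraction.
\end{proof}

Put $\vM_k[s]=\iota_s^*\vM_k\iota_s$ for $s\in\Delta_{j_k}\Z$. Let $\vS(t',t)$ be
the product of these operators over $s\in[t,t')$ for the sign $+$ and over
$s\in(t,t']$ for the sign $-$. Later times stand to the left. At equal times we
use a fixed order in which the sign $-$ acts first. Then
$\vS(t'',t')\vS(t',t)=\vS(t'',t)$, and each factor preserves tameness. This is
the modified dynamics, in the interaction picture.

\subsection{Links and paths}

\begin{lemma}\label{l:link}
Fix $n$. Let $\mathcal R$ be an ordered product of at most $n$ factors of
$\vS(t',t)$, and let $\tau=t'-t>0$. If
$\|L_{t',z'}\mathcal RL_{t,z}^*\|\ge T^{-n}$, then
\[
|x'_{ij}-x_{ij}|\le\omega_0(\tau+|x_{ij}|^{3/4}).
\]
If moreover $c$ is $D$-separated at $x$, $D\ge\omega_0^2\tau$ and
$f'=f'\pi_c$ is a functional of bounded norm, then
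\[
|f'(v'-v)|\le\omega_0D^{-1/2},\qquad
|f'(x'-x-\tau v)|\le\omega_0(\tau+\rho_{f'}(x))^{3/4}.
\]
\end{lemma}
\begin{proof}
We follow a vector $L_{t,z}^*u$ through the product, using Lemma~\ref{l:prop}.
Operators acting inside the clusters of $c$ commute with $f'(p)$. The other
operations have the following effects, in the sense of $O(\cdot)$.
\begin{enumerate}[(a)]
\item A label determines $x_{ij}$ within $\ell(|x_{ij}|)$. It determines $f'(p)$
within $D^{-3/4}$ plus the largest $1/\ell(|x_{ij}|)$ over intercluster pairs. The
term $D^{-3/4}$ covers the switches, which matter only if $D\le C\Lambda R$.
\item The dynamics changes $f'(p)$ by $D^{-\mu}$.
\item The operators $B$, $\Xi$, $\Xi_i$ and $\varphi_\nu$ change $f'(p)$ by at most
$D^{-3/4}$ and positions by at most $R^{1/4}$. For $\varphi_\nu$ note that it
varies on the scale $\rho_f/R^2\ge\rho_f^{4/5}$.
\item The operator $F_{i\nu}E_i$ changes positions by at most $1/\theta_i$. Indeed
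$E_i$ moves $y$ and $\eta$ through angles $O(1/G_i)$. It changes $f'(p)$ only if
$S$ meets two clusters of $c$. In that case $D\le C\Lambda R$, and by
Lemma~\ref{l:prop}(iii) the change is at most $K/G_i\le D^{-1/2}$.
\end{enumerate}
The displacements in (c) and (d) move the clusters of $g$ rigidly, and they occur
only where $g$ is $R/(4\Lambda)$-separated. So they change $x_{ij}$ by at most
$|x_{ij}|^{3/4}$. Adding up these effects proves the lemma.
\end{proof}

We say that $z$ at time $t$ and $z'$ at time $t'$ are \emph{linked} if
$\|L_{t',z'}\vS(t',t)L_{t,z}^*\|\ge T^{-n}$. Here $n$ is a constant, which is
increased a number of times depending only on $J$. The two labels may have
different cutoffs $K$. A \emph{path} on $[t_0,t_1]$ assigns a label, with
position $x(t)$ and velocity $v(t)$, to each time, in such a way that the ends of
every non-trivial interval $[l\Delta_j,(l+1)\Delta_j]\cap[t_0,t_1]$ are linked. We
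also allow concatenations of paths at \emph{break points}. The same definitions
with $\vS=1$ give \emph{unmodified} links and paths.

\begin{lemma}\label{l:refine}
Linked labels are the ends of a path. The same holds in the unmodified case.
\end{lemma}
\begin{proof}
Insert $L_s^*L_s$, with cutoff larger by a factor $\lambda$, at the intermediate
times $s\in\Delta_1\Z$. By \eqref{resol} the error is negligible. We obtain a
product of at most $T$ block matrices $L_{s'}\vS(s',s)L_s^*$, each a contraction
up to a negligible error. Deleting all entries of norm below $T^{-n-C}$ changes
the product by less than $T^{-n}/2$. So the given entry is still nonzero, and
there is a chain of links. Refine each of these links in the same way with
$\Delta_2$, and so on.
\end{proof}

Lemma~\ref{l:link} applies to unmodified links, and we show in
Proposition~\ref{p:comp} that it applies to all links. An interval of length
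$\tau$ with at most $\tau^\gamma$ break points is a union of at most
$\tau^{1/100}$ links of the path. Summing over them, we obtain for
$\tau=|t'-t|>0$
\begin{equation}\label{P0}
|x_{ij}(t')-x_{ij}(t)|\le\omega(\tau+|x_{ij}(t)|^{4/5}).
\end{equation}
If $c$ is $\omega\tau$-separated at $x(t)$ and $f=f\pi_c$ has bounded norm, then
also
\begin{equation}\label{P1}
\begin{split}
|f(v(t')-v(t))|&\le\omega\tau^{-2/5},\\
|f(x(t')-x(t)-(t'-t)v(t))|&\le\omega(\tau+\rho_f(x(t)))^{4/5}.
\end{split}
\end{equation}

For an interval of length at most $5\tau$, the \emph{local systems} are the sets
$S$ obtained by joining particles within distance $\omega^2\tau$ at its first
time. Throughout the interval they have size $O(\omega^2\tau)$ and are
$\omega^2\tau/2$-separated.

\subsection{Counting passages}
A \emph{$(\Delta,\Lambda)$-passage} is a time $t\in\Delta\Z$ at which some pair
has $|x_{ij}(t)|\le\Lambda\Delta$ and
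$|x_{ij}(t+\Delta)-x_{ij}(t)|\ge\Delta/\Lambda$.

\begin{lemma}\label{l:count}
Let $\Delta=\Delta_{j_k}\ge\Delta_J^2$ and $\omega^2\le\Lambda\le\Delta^{1/1000}$. A
path obeying \eqref{P0} and \eqref{P1} has at most $\Lambda^{C_k}$
$(\Delta,\Lambda)$-passages, where $C_k$ depends only on $j_k$.
\end{lemma}

To meet the first hypothesis, we keep from now on only those $k$ for which
$\Delta_{j_k}\ge\Delta_J^2$.

\begin{proof}
\Step{I} Let $\tau\simeq\Delta^{1.01}$ be a power of $2$, and let $S$ be a local
system for an interval of length at most $5\tau$. On $\bX^S$ put
$\Psi_0=\sum_{i,j\in S}m_im_j|x_{ij}|$. Let $\Psi$ be one of
\[
\Psi_0,\qquad\Psi_0+c_0\,e\cdot x_{ij},\qquad\Psi_0-c_0|x_{ij}|,
\]
where $|e|=1$ and $c_0$ is small. Then $\Psi$ is convex and Lipschitz. By Jensen's
inequality, $\Psi(x)-\Psi(x_c)\ge c_0|x^c|$ for all decompositions $c$ of $S$. We
claim that $\Psi(x(t))$ is within $\Delta^{0.97}$ of a convex function of $t$.

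Take steps $\tau'\simeq\tau^{0.95}$, let $D=\omega\tau'$, and put
\[
\widetilde\Psi(x)=\max_c\big(\Psi(x_c)+DC_0^{\,\#S-\#c}\big)=\Psi(x)+O(D).
\]
A maximizing $c$ has $|x^c|\le CDC_0^{\,\#S-\#c}$. If it were not $D$-separated,
joining two of its clusters would increase the expression, for large $C_0$. So
\eqref{P1} applies to the maximizer at time $t$. Using this same $c$ at the times
$t\pm\tau'$, we find that the second difference of $\widetilde\Psi(x(t))$ is at
least $-C\omega^3\tau^{0.8}$. The total deviation from convexity is therefore
$O(\omega^3\tau^{0.9}+D)$, which proves the claim.

\Step{II} For three times at mutual distances at least $\Delta$, write
$[\,\cdot\,]$ for the second slope minus the first. By Step I,
\[
\big|[x_{ij}]\big|+\big[|x_{ij}|\big]\le C([\Psi_0]+\Delta^{-0.03}),\qquad
\big|[x_{ij}]\big|\le C([\Psi_0]+\Delta^{-0.03}).
\]
Let the pair $ij$ have a passage at $t$, and put $s=100\Lambda^2\Delta$. Suppose
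$[\Psi_0]\le c_0/\Lambda$ for both triples $(t-s,t,t+\Delta)$ and $(t-s,t,t+s)$.
Then the mean velocities of $x_{ij}$ on $[t-s,t]$ and $[t,t+s]$ exceed
$1/(2\Lambda)$ in length. So $[|x_{ij}|]\ge1/(2\Lambda)$ for the second triple,
which is a contradiction. Hence the slope of the convex approximation to
$\Psi_0$ increases by at least $c_0/\Lambda$ on $[t-s,t+s]$.

By \eqref{P0} this slope is $O(\omega)$, except within $\Delta$ of the ends. So an
interval $[l\tau,(l+1)\tau]$ contains at most $C\Lambda^4$ passages. If it
contains one and is not within $3\tau$ of an end of the path, the slope has
modulus at least $c_0/\Lambda$ on one of its second neighbours. That gives a
$(\tau,C\Lambda)$-passage there. The numbers of passages therefore satisfy
\[
n(\Delta,\Lambda)\le C\Lambda^4\big(n(\tau,C\Lambda)+1\big).
\]
Iterate until $\tau>T$.
\end{proof}

\subsection{Comparison with the true dynamics}

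\begin{prop}\label{p:comp}
There is $\sigma=\sigma(J)>0$ such that $\|\vS(t',t)\psi-\psi\|\le T^{-\sigma}$ for
$\lambda^{J+5}$-tame $\psi$ with $\|\psi\|\leq1$. On such vectors any ordered product of
factors of $\vS$ is, up to $O(T^{-n})$, a signed sum of $T^{C_n}$ ordered products
of at most $C_n$ factors. In particular Lemma~\ref{l:link} and its proof apply to
all links with cutoffs at most $\lambda^{J+5}$.
\end{prop}
\begin{proof}
\Step{I} Use labels with cutoff $\lambda^{J+6}$. Let $\vB_k$ be the set of labels
at which $g$ is $R/(8\Lambda)$-separated, $|x^S|\le9\Lambda R$ and
$|\eta|\ge1/(8\Lambda)$. By \eqref{P1}, a visit of a path to $\vB_k$ at a time in
$\Delta\Z$ is a $(\Delta,\Lambda^5)$-passage.

Consider the positive matrix
$(\one_{\vB_k}L_tL_s^*\one_{\vB_k})_{t,s\in\Delta\Z}$. Let $X$ be its strictly
lower triangular part, with the label entries below $T^{-C}$ deleted. A nonzero
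entry of $X^n$ gives, by Lemma~\ref{l:refine}, an unmodified path with $n$
passages. By Lemma~\ref{l:count}, $X^{n_0}=0$ for some
$n_0\le2\Lambda^{5C_k}$. The condition on break points holds by \eqref{kappa}.

Positivity gives $X+X^*+2\ge0$. So $X'=X(2+X)^{-1}$ is a nilpotent contraction,
and $X=2\sum_{n\ge1}X'^n$ has norm at most $2n_0$. Thus
\[
\sum_{t\in\Delta\Z}\|\one_{\vB_k}L_t\psi\|^2\le5n_0\|\psi\|^2 .
\]
By \eqref{kappa}, the column operator
$\vT=(\varepsilon_k^{1/2}\one_{\vB_k}L_t)_{k,t}$ has norm at most $T^{-\sigma}$ for
some $\sigma>0$.

\Step{II} Write $\vS=\prod(1-Z_l)$ with $Z_l=1-\vM_k[t]$. Let $\vS_q$ be the sum
of the ordered products of $q$ factors $-Z_l$. By Lemma~\ref{l:prop},
$B\iota_tL_{t,z}^*$ is negligible for $z\notin\vB_k$. On tame vectors we may
therefore put $L_t^*\one_{\vB_k}L_t$ on both sides of each $Z_l$. By
Lemma~\ref{l:small} this gives
$\vS_q=\vT^*\widehat Z(\mathcal L\widehat Z)^{q-1}\vT$ up to a negligible error.
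Here $\widehat Z$ is bounded and $\mathcal L$ is the triangular part of
$\vT\vT^*$. A dyadic decomposition gives $\|\mathcal L\|\le C\|\vT\|^2\log T$.
Hence $\|\vS_q\psi\|\le T^{-3q\sigma/2}$.

The remainder after order $q$ is a sum of at most $CT$ terms, each a bounded
operator applied to some $\vS_q\psi$ for a shorter product. Both assertions
follow by taking $q$ large.
\end{proof}

\subsection{Fragments are never aimed}

\begin{lemma}\label{l:noaim}
Let $k$ have type $(f,S,g,+)$, and let $\Delta_J\le R^{1/4}$. Let $s$ and
$t_2\in\Delta\Z$ be times with $t_2-s\ge R^2$. No path without break points in
$[s+R^{1/2},t_2]$ has all of the following properties on that interval. Here
$r=t-s$, and $\eta_0$ is a vector with
$\Lambda^{-1/3}\le|\eta_0|\le\Lambda^{1/3}$.
\begin{enumerate}[(1)]
\item $g$ is $\Lambda^{-1/3}r$-separated and $|x^S(t)|\le\Lambda^{1/3}r$.
\item $|\eta(t)-\eta_0|+|y(t)/r-\eta_0|\le|\eta_0|/10$.
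\item Either $|f(v(t_2))|\le1/R$, or at all these times
\[
\rho_f(x)\ge R^{11},\qquad|f(x)|\ge\rho_f(x)/\Lambda,\qquad
|f(x)\wedge f(v(t_2))|\le|f(x)|/R .
\]
\end{enumerate}
For the sign $-$ the same holds with time reversed.
\end{lemma}
\begin{proof}
The second case is the adjoint of the first. Suppose such a path exists.

\Step{I} For $r\ge\Lambda\Delta$, and as long as $|y|\le2R$, the quantity $|y|$
grows by at least $\Delta|\eta_0|/2\gg h$ in each step $\Delta$. Let $t_1$ be the
first multiple of $\Delta$ after $s+\Lambda\Delta$ at which switch $k$ is out, and
let $t_0=t_1-\Delta$. Then $|y(t_0)|\le R+h$ and $|y(t_1)|\ge R-h$. The switch is
out at all later multiples of $\Delta$, and $\Xi=1$ near $x(t_0)$. There are two
cases.
\begin{enumerate}
\item[(A)] $|y(t_0)|\le R-7h$. Then $\Xi_1=1$ at $t_0$. The operator $Y_1$ acts at
no other time of the interval, and $Y_2$ acts at most at $t_0$ and $t_1$.
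\item[(B)] $|y(t_0)|>R-7h$. Then $\Xi_2=1$ at $t_0$. The operator $Y_2$ acts at no
other time of the interval, and $Y_1$ acts at most at $t_0-\Delta$ and $t_0$.
\end{enumerate}
Cover $[s+R^{1/2},t_0]$ and $[t_1,t_2]$ by links of maximal length not exceeding
$r/\Lambda$. In each range $[r,2r]$ there are at most $C\Lambda r^{2\gamma}$ of
them. We apply (a)--(d) from the proof of Lemma~\ref{l:link}.

\Step{II} Before $t_0$ the switch is in, so the pairs in $S$ have
$\ell\le\Lambda^{1/2}r^{1/2}$. Modifications on larger scales move $S$ rigidly.
Those on smaller scales displace it by less than $R^{1/10}$. Each link therefore
changes $\eta$ by at most $\Lambda r^{-1/2}$, and $y$ deviates from free motion by
at most $\Lambda r^{1/2}$. So $y\wedge\eta$ changes by at most
$C\Lambda^2r^{1/2}$. Initially $|y\wedge\eta|\le\Lambda R^{1/2}$. Summing, and
adding $\Lambda/\theta_1$ when $Y_1$ acts, we get at time $t_0$
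\begin{equation}\label{E}
|y\wedge\eta|\le R^{\frac12+\frac\delta2}\text{ in case (A)},\qquad
|y\wedge\eta|\le R^{\frac12+\frac{5\delta}2}\text{ in case (B)}.
\end{equation}

After $t_1$ the switch is out. Each link changes $f(v)$ by at most
$\Lambda\min(r^{-1/2},R^{-\frac12-6\delta})$, since $\mu=\frac12+10\delta$.
Summing, and adding $\Lambda/G_2$ when $Y_2$ acts, we get
\begin{equation}\label{F}
|f(v(t_1)-v(t_2))|\le R^{-\frac12-\frac{5\delta}2}\text{ in case (A)},\qquad
\le R^{-\frac12-5\delta}\text{ in case (B)}.
\end{equation}

\Step{III} Let $i=1$ in case (A) and $i=2$ in case (B). In the link $[t_0,t_1]$
expand all factors other than $\vM_k[t_0]$ by Proposition~\ref{p:comp}. Each
resulting matrix element has the form $\inp{u',(1-Y_i)u}$. Here $u$ is propagated
forward from the label at $t_0$, and $u'$ backward from the label at $t_1$.

By (a)--(d), the bound \eqref{E} holds for the operator $y\wedge\eta$ on
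$\varphi_\nu u$. Thus $\Xi_i\Xi u=u$ and $E_i\varphi_\nu u=\varphi_\nu u$ up to
negligible errors. Likewise \eqref{F} holds for $f(p)-f(v(t_2))$ on
$\varphi_\nu u'$. With (2) and (3) this gives
$F_{i\nu}\varphi_\nu u'=\varphi_\nu u'$ up to a negligible error. Since
$\sum\varphi_\nu^2=1$, the matrix element is negligible. So the labels at $t_0$
and $t_1$ are not linked, which is a contradiction.
\end{proof}

\section{Structure of the paths}\label{s:paths}

In this section $T$ runs through a sequence tending to infinity, and
$J=J(T)\to\infty$ so slowly that Section~\ref{s:mod} applies. For each $T$ a path
on $[0,T]$ with at most one break point is given. Times and vectors are sequences
indexed by $T$, and statements are meant along a fixed free ultrafilter. In
particular, objects chosen from a fixed finite set can be taken independent of
$T$.

A quantity is \emph{small} if its modulus is at most $T^{-\sigma}$ for some fixed
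$\sigma>0$. It is \emph{large} if its modulus is at least $T^\sigma$ for some fixed
$\sigma>0$, and \emph{moderate} if it is not large. We write $\approx$ for equality
up to a small error. The numbers $\omega$ and $\Delta_J$ and all velocities are
moderate, while $\Lambda_k$ is large for each fixed $k$.

We use two elementary facts. A maximum over a finite set is attained, so bounds
that hold for every choice of a time in an interval hold uniformly. By the
diagonal argument, countably many intervals have a common point if any finitely
many of them do.

Let $c(t)$ be the decomposition into groups of particles at moderate distance,
and put $\bar v(t)=\pi_{c(t)}v(t)$. A time $s$ is an \emph{event} if for every
$\sigma>0$ there are a time $t$ and a pair with
\[
|t-s|\le T^\sigma,\qquad|x_{ij}(t)|\le T^\sigma,\qquad\bar v_{ij}(t)\not\approx0 .
\]
Events at moderate distance from each other are identified.

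\subsection{Motion between events}

\begin{lemma}\label{l:gap}
Let $u_0,\dots,u_n\in\bX^S$ and $|u_{k+1}-u_k|\le w$. Suppose that
$|\pi_a(u_l-u_k)|\le w$ whenever $k\le l$ and every pair $b\not\le a$ in $S$
satisfies
\[
|u_k^b|\ge w,\qquad|u_j^b-u_k^b|\le|u_k^b|/2\quad(k\le j\le l).
\]
Then $|u_l-u_0|\le Cw$ for all $l$, where $C$ depends only on the masses.
\end{lemma}
\begin{proof}
We find $C_a\ge1$ such that $|u_k^b|\ge4C_aw$ for all $b\not\le a$ implies
$|u_l-u_k|\le C_aw$ for all $l\ge k$. The case of one cluster is the lemma.

Assume this for all finer decompositions, with largest constant $C'$. Choose $C''$
so that, if $|u^a|\ge C''w$, there is $a'\lneq a$ with $|u^b|\ge4C'w$ for all
$b\le a$, $b\not\le a'$. Put $C_a=2C''+2C'+4$. Let $j\ge k$ be the first index, if
any, with $|u_j^a|\ge C''w$. Up to $j$ the component $u^a$ changes by at most
$(2C''+1)w$. Induction on $l$ and the hypothesis give $|u_l-u_k|\le(2C''+2)w$ up
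to $j$. From $j$ on, the assertion for $a'$ applies.
\end{proof}

An interval of large length $\tau$ is \emph{straight} if there is $u$ such that,
for all $t,t'$ in it, $\bar v(t)\approx u$ and
\begin{equation}\label{straight}
x_{ij}(t')-x_{ij}(t)=(t'-t)u_{ij}+\text{small}\cdot\tau
+\text{moderate}\cdot|x_{ij}(t)|^{4/5}.
\end{equation}

\begin{lemma}\label{l:straight}
An interval of large length without events is straight.
\end{lemma}
\begin{proof}
By \eqref{P1} straightness need only be checked inside each local system $S$.
Divide the interval into steps $[t_k,t_{k+1}]$ of length
$\Delta\simeq\tau^{0.99}$.

\Step{I} Suppose $\bar v_{ij}\approx0$ at all times for all pairs inside local
systems. We apply Lemma~\ref{l:gap} to $u_k=x^S(t_k)/\tau$. Its steps are small by
\eqref{P0}. While $a$ is $\omega\Delta$-separated, $\pi_av^S$ is an average of
$\bar v^S$ and so is uniformly small. By \eqref{P1}, $\pi_au$ then has a small
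total change. So the hypothesis holds with a small $w$, and the interval is
straight.

\Step{II} Suppose instead that all subintervals of length $2\Delta$ are straight.
We apply Lemma~\ref{l:gap} to $u_k=(x^S(t_{k+1})-x^S(t_k))/\Delta$. We have
$u_k\approx\bar v^S$ on the $k$th step, and $w_0=\max|u_{k+1}-u_k|$ is small. Put
$w=w_0^{1/3}+\tau^{-0.1}$. On a range of indices as in the hypothesis, each pair
$b\not\le a$ advances by at least $w\Delta/2$ per step in a fixed direction. So
$a$ is $\omega\Delta$-separated at all but $C\omega/w$ indices. By \eqref{P1},
$\pi_au$ changes by at most
\[
C\omega w_0/w+C\omega^3\tau^{1.8}/\Delta^2\le w .
\]
Again the interval is straight.

\Step{III} By Step II, an interval that is not straight contains a nested
sequence of such intervals, with lengths $\simeq\tau^{0.99^n}$. By Step I, a common
point of them is an event.
\end{proof}

A \emph{piece} is an interval of large length with no event except possibly at
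its ends. It has a velocity $u$, and $\bar v\approx u$ at large distance from the
ends. By \eqref{P0}, formula \eqref{straight} holds up to the ends, with
$\tau=|t'-t|$ whenever this is large.

An event $s$ is a \emph{split} if it is followed by a piece whose velocity has
$\pi^{c(s)}u\not\approx0$. It is a \emph{merger} if it is preceded by such a piece.
It can be both. An event with pieces on both sides is a split or a merger, by the
definition of events. For the two velocities $u^\pm$, \eqref{P1} gives
\begin{equation}\label{mom}
\pi_{c(s)}u^+\approx\pi_{c(s)}u^- .
\end{equation}

\subsection{Splits are permanent}
Let a piece with velocity $u$ start at $s$. We say that $f\in\vF$ \emph{aims at
$t_*$ from $s$} if $t_*-s$ is large,
\[
f(u)+\frac{f(x(s))}{t_*-s}\approx0,\qquad\text{and}\qquad
\frac{\rho_f(x(s))}{t_*-s}\text{ is moderate}.
\]
We allow $t_*=\infty$, which means $f(u)\approx0$.

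\begin{lemma}\label{l:trace}
If $f$ aims at $t_*$ from $s$ and $c=c(s)$, then $f(u)\approx f(\pi_cu)$. If
moreover $(s_0,s)$ is a piece, then $f\pi_c$ aims at $t_*$ from $s_0$.
\end{lemma}
\begin{proof}
Let $g$ be the refinement of $c$ defined by $u_i\approx u_j$. Replacing $f$ by
$f\pi_g$ affects neither the hypothesis nor the conclusion. Suppose that
$\eta_0=f(u^S)\not\approx0$ for some cluster $S$ of $c$.

Choose $t_2$ on the piece with $t_2-s\simeq T^{\sigma}$ and $\sigma>0$ small, so
that no break point lies in $[s,t_2]$ at large distance from $s$. By
\eqref{straight}, properties (1) and (2) of Lemma~\ref{l:noaim} hold for all large
$r\le t_2-s$, with moderate numbers in place of $\Lambda^{1/3}$. Also
$f(v(t_2))\approx f(u)$. If this is not small, then $t_*<\infty$. In that case, on
$[s,t_2]$, $\rho_f$ is large, $\rho_f/|f(x)|$ is moderate, and
$f(x)\wedge f(v(t_2))/|f(x)|$ is small.

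Hence (1)--(3) hold for every sufficiently large fixed $k$ of type $(f,S,g,+)$,
after rounding $t_2$. This contradicts Lemma~\ref{l:noaim} and proves the first
assertion. The second follows from it, \eqref{mom} and \eqref{straight}.
\end{proof}

\begin{lemma}\label{l:perm}
Let $I$ contain finitely many events, and let $s$ be a split followed by a piece
in $I$. There is a set $A$ of particles, dividing a cluster of $c(s)$, with the
following property. For $i\in A$ and $j\notin A$, we have $u_{ij}\not\approx0$ on
all later pieces, and $x_{ij}(t)/(t-s)\not\approx0$ whenever $t\in I$ and $t-s>0$
is large. Consequently $I$ contains at most $2N$ events.
\end{lemma}
\begin{proof}
Let $u'=\pi^{c(s)}u$, where $u$ is the velocity after $s$. Choose $i_0$ maximizing
$|u'_i|$, and let $A=\{i\mid u'_i\approx u'_{i_0}\}$. For $j\notin A$,
\begin{equation}\label{extreme}
u'_{i_0}\cdot(u'_{i_0}-u'_j)\ge\tfrac12|u'_{i_0}-u'_j|^2\not\approx0 .
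\end{equation}
Since $u'$ has zero momentum in each cluster, $A$ divides the cluster of $i_0$.

Suppose the property fails, at a time $t_*$ or on a piece; in the second case put
$t_*=\infty$. Choose the failure with the fewest events strictly between it and
$s$. Then no cluster at these events meets both $A$ and its complement.

Let $s'\ge s$ be the last event before the failure. If $t_*<\infty$, then
$(t_*-s')/(t_*-s)$ is not small, since otherwise \eqref{P0} would give a failure
at $s'$. So in both cases $x_{ij}$ aims at $t_*$ from $s'$. Applying
Lemma~\ref{l:trace} finitely many times, we find $f\in\vF$ that aims at $t_*$ from
$s$. It is a weighted mean over $A$ minus a weighted mean over the complement. So
$f(u')\not\approx0$ by \eqref{extreme}, which contradicts Lemma~\ref{l:trace}.

Each split thus divides a set that no earlier split has divided. There are at
most $N-1$ splits and, by time reversal, at most $N-1$ mergers. The two ends of
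$I$ may also be events.
\end{proof}

\subsection{Finiteness and absence of returns}

\begin{prop}\label{p:finite}
The path has finitely many events.
\end{prop}
\begin{proof}
We prove by induction on $a$ that an interval $I$ contains finitely many events
if all pairs $b\not\le a$ stay at large distance on $I$. For the finest
decomposition there are no events. Assume the assertion for all decompositions
finer than $a$.

\Step{I} If $|x^a(t)|$ is large, then $c(t)\lneq a$. So the induction hypothesis
applies near $t$, and $t$ has pieces on both sides.

\Step{II} A piece with $u^a\not\approx0$ extends, in each direction, to an event
or to an end of $I$. To see this, let $a'\lneq a$ be the refinement defined by
$u_i\approx u_j$, and let $t$ lie well inside the piece. Let $t_\sigma$ be the
first later time at which a pair $b\not\le a'$ is within $T^\sigma$, or else the end
of $I$. The induction hypothesis applies on $[t,t_\sigma]$. We are done if one of
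these intervals contains an event or reaches the end.

Otherwise they are all straight. Along a sequence $\sigma\to0$ the same pair
occurs at $t_\sigma$. It belongs to $a$, so its relative velocity is not small. By
\eqref{straight}, $0\le t_{\sigma'}-t_\sigma\le T^{2\sigma}$ for $\sigma'<\sigma$ in
the sequence. A common point of the intervals $[t_\sigma,t_\sigma+T^{2\sigma}]$ is
then the first event after $t$.

\Step{III} Start from a split. By Lemma~\ref{l:perm}, $u^a\not\approx0$ on each
following piece and $|x^a|$ is large at each following event. So Steps I and II
take us from one event to the next, and we reach the end of $I$ after at most $2N$
events. Since this holds for every split, there are finitely many splits. The same
holds for mergers.

\Step{IV} Let $s$ be an event other than an end of $I$. If $|x^a(s)|$ is large, it
is a split or a merger by Step I. Otherwise take a small $\sigma$ and a time $t$ as
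in the definition of an event, say $t>s$. Then $\bar v^a(t)\not\approx0$, so
$|x^a(t)|$ is large. If $t$ is an event, it is a split or a merger. If not,
Step II gives a last event $s'$ in $[s,t]$. Either $|x^a(s')|$ is large, or
$c(s')=a$ and $s'$ is a split. In all cases there is a split or a merger within
$T^\sigma$ of $s$. As there are finitely many of these and $\sigma$ is arbitrary,
$s$ is one of them.
\end{proof}

\begin{cor}\label{c:noreturn}
Suppose $x(0)$ is moderate. If $t_*$ is large and $x_{ij}(t_*)/t_*\approx0$, then
$x_{ij}(t)/t\approx0$ for all large $t\le t_*$.
\end{cor}
\begin{proof}
Suppose $x_{ij}$ aims at $t_*$ from the start of the last piece before $t_*$, and
no merger occurs at a large time before $t_*$. By Lemma~\ref{l:trace} and
\eqref{mom}, $u_{ij}$ is unchanged at each earlier event, and $x_{ij}$ keeps
aiming at $t_*$. So $x_{ij}(t)/t\approx u_{ij}$ for all large $t\le t_*$. If
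$x_{ij}(t_*)/t_*\approx0$, this forces $u_{ij}\approx0$.

Apply this to an incoming pair at the first merger at a large time. It shows that
there is no such merger. For a general $t_*$, first move $t_*$ back to the earliest
event $s$ with $(t_*-s)/t_*\approx0$, if there is one. This is harmless by
\eqref{P0}. Then $x_{ij}$ aims at $t_*$ as required.
\end{proof}

\section{A maximal velocity bound}\label{s:max}

\begin{prop}\label{p:max}
For every $\psi\in\vH$,
$\lim_{R\to\infty}\liminf_{t\to\infty}\|\one(|x|>Rt)\psi(t)\|=0$.
\end{prop}
\begin{proof}
By density we take a unit vector $\psi=\iota_0^*u$ with
$u\in C_c^\infty(\R\times\bX)$. Let $T_n=2^{2^n}$. Measure $\iota_{T_n}\psi$, first
in position by a smooth quadratic partition of unity of width $T_n^{0.9}$, and
then exactly in $p$. This defines a positive operator valued measure $\mathsf M_n$
on $\bX\times\bX$ and a probability $\nu_n=\inp{\mathsf M_n}_\psi$.

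An outcome $(x',v')$ is \emph{compatible} with a label $(x,v)$ at time $T_n$ if
$|x'-x|\le T_n^{0.95}$, and $|\pi_a(v'-v)|\le T_n^{-0.4}$ for every $a$ that is
$T_n^{0.95}$-separated at $x$. By Lemma~\ref{l:prop},
$\mathsf M_n(\Omega)^{1/2}L^*_{T_n,z}$ is negligible if no point of $\Omega$ is
compatible with $z$.

\Step{I} Take $T=T_{n+1}$. Call outcomes at $T_n$ and $T_{n+1}$ \emph{related} if
they are compatible with the labels of one path on $[0,T]$ that has its break
point at $T_n$ and satisfies $|x(0)|\le\omega$.

Let $\Omega$ be a Borel set of outcomes at $T_n$, and $\Omega'$ the set of outcomes
related to it. Let $\Pi=\sum L_{T_n,z}^*L_{T_n,z}$, summed over the labels with
cutoff $\lambda^2$ that are compatible with some point of $\Omega$. Insert labels
at the times $0$ and $T$. By Lemma~\ref{l:refine},
\[
(1-\mathsf M_{n+1}(\Omega'))\,\vS(T,T_n)\,\Pi\,\vS(T_n,0)\psi
\]
is negligible. By Proposition~\ref{p:comp} we may remove both factors $\vS$, with
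an error $O(T^{-\sigma})$. Since $0\le\Pi\le1$, the number $q=\inp\Pi_\psi$
satisfies
\[
\nu_n(\Omega)\le q+O(T^{-\infty}),\qquad
q\le\nu_{n+1}(\Omega')^{1/2}q^{1/2}+O(T^{-\sigma}).
\]
If $J(T)$ grows slowly enough, then for large $n$ and all $\Omega$,
\[
\nu_n(\Omega)\le\nu_{n+1}(\Omega')+1/\log T .
\]
The relation is a finite union of product sets. So the marriage theorem
\cite{St} gives a coupling of $\nu_n$ and $\nu_{n+1}$ under which the outcomes
are related with probability at least $1-1/\log T$. Join these couplings into a
Markov chain $(x_n,v_n)$. Since $\sum1/\log T_n<\infty$, almost surely all but
finitely many consecutive outcomes are related.

\Step{II} Fix such a realization. We show that $x_n/T_n$ converges. The laws of
$x_n/T_n$ are then tight, which proves the proposition.

Put $d_n(a)=\min_{b\not\le a}|x_n^b|/T_n$, with $d_n=1$ for one cluster. Choose $a$
with the most clusters subject to
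\[
\limsup_n\frac{\log d_n(a)}{\log T_n}\ge0 .
\]
We claim that there is $\sigma>0$ such that, for all large $n$ with
$d_n(a)\ge T_n^{-\sigma}$,
\begin{equation}\label{step}
|\pi_a(v_{n+1}-v_n)|+|x_{n+1}/T_{n+1}-\pi_av_{n+1}|\le T_n^{-\sigma}.
\end{equation}

If not, choose indices $n\to\infty$ at which this fails for
$\sigma=1,\frac12,\frac13,\dots$, and apply Section~\ref{s:paths} to the
corresponding paths. Then $d_n(a)$ is not small. By
Corollary~\ref{c:noreturn}, $|x^b(t)|/t$ is not small for $b\not\le a$ and
$T_n\le t\le T_{n+1}$. So \eqref{P1} applies with $c=a$ on moderately many
intervals covering $[T_n,T_{n+1}]$. It gives
\[
\pi_av_{n+1}\approx\pi_av_n\approx\pi_ax_{n+1}/T_{n+1}.
\]
The choice of $a$ forces $x^a_{n+1}/T_{n+1}\approx0$. So the left side of
\eqref{step} is small, which is a contradiction.

Corollary~\ref{c:noreturn} also shows that $d_{n+1}(a)$ is not small along a
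sequence where $d_n(a)$ is not small. So there are arbitrarily large $n$ with
$d_n(a),d_{n+1}(a)\ge T_n^{-\sigma/2}$. Start from such an $n$. By induction,
\eqref{step} holds at all indices $l\ge n$, because it keeps $x_l/T_l$ within
$CT_n^{-\sigma}$ of $x_{n+1}/T_{n+1}$ for $l>n$. Hence $x_l/T_l$ converges.
\end{proof}

\section{Proof of Theorem \ref{thm:vel}}\label{s:vel}

\subsection{A commutator calculus}
We return to the variables of Condition~\ref{cond}, and we may assume $\mu\le1$.
Let $m=t^\rho r(x/t^\rho)$ with $0<\rho\le1$, where $r$ is a Yafaev function or an
adapted function in $C_c^\infty$. Put
$M=\bD m=\partial_tm+\Re(\nabla m\cdot p)$. Since $r$ is adapted,
\begin{equation}\label{DM}
\bD M=\tilde p\cdot m''\tilde p+(1-\rho)O(t^{\rho-2})+O(t^{-\rho(1+\mu)}),\qquad
\tilde p=p-\rho x/t .
\end{equation}
For $\rho=1$ we write $M=M_r$.

Our observables $B$ are $M_r$ and $r(x/t)$, and two more in Section~\ref{s:AC}.
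They are real first order operators with the following property, for some
$\kappa\in(\frac13,1]$; in this section $\kappa=1$. Apart from a multiple of $B$ and
a term integrable in norm, $\bD B$ is an operator of order at most two with
coefficients $O(t^{-\kappa})$. Each commutation of $B$ with $p$, with another
observable or with this operator gains a factor $t^{-\kappa}$ and does not raise
the order.

A \emph{factor} is an operator $h(B)$ with $h'\in C_c^\infty$. We tacitly cut off
the Fourier transform of $h$ at $|s|\le t^\kappa$, which changes $h(B)$ by
$O(t^{-\infty})$. In this range the flows $\e^{\i sB}$ are uniformly bounded on each
$H^k$, and so are the factors. An \emph{error} is a form on $H^2$ of size
$O(t^{-1-\epsilon})$ for some $\epsilon>0$. Expanding in commutators and using
$3\kappa>1$, we get
\begin{equation}\label{chain}
\bD h(B)=\phi(B)(\bD B)\phi(B)+\text{error}\qquad\text{if }h'=\phi^2,\
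\phi\in C_c^\infty .
\end{equation}
The first commutators cancel by symmetry. Every $h'\in C_c^\infty$ is a difference
of two such squares, supported near $\supp h'$.

A bounded family of solutions $u_s$ is \emph{regular} if
$\|u_s(t)\|_{H^2}\le C_\epsilon t^\epsilon$ for all $t\ge s$ and $\epsilon>0$. An
operator $Q(t)$ is \emph{smooth} if $\sup_s\int_s^\infty\|Qu_s\|^2dt<\infty$ for
every regular family. A form is \emph{integrable} if it is a sum of errors and of
terms $Q_1^*O(1)Q_2$ with $Q_1,Q_2$ smooth. If $\Phi$ is bounded and
$\bD\Phi\mp Q^*Q$ is integrable, then $Q$ is smooth.

By \eqref{DM} and \eqref{chain}, for each Yafaev function $r$ and
$\phi\in C_c^\infty$,
\begin{equation}\label{Q}
Q=t^{-1/2}r''(x/t)^{1/2}\tilde p\,\phi(M_r)\quad\text{is smooth,}
\end{equation}
and $\bD h(M_r)$ is integrable. The square root of a nonnegative matrix with
bounded second derivatives is Lipschitz. Hence the commutator of a factor with
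such a $Q$, or with its analogue for another observable, is $O(t^{-3\kappa/2})$
from $H^2$ to $L^2$, and so is smooth. Thus factors can be moved past these
operators, and we do this without comment.

\begin{lemma}\label{l:conv}
Let $U_1,U_2$ be dynamics obeying Corollary~\ref{c:H2}, and let $\Phi$ be a
product of factors. If the derivative of $U_2^*\Phi U_1$ is given by an integrable
form, then $U_2^*\Phi U_1$ converges strongly.
\end{lemma}
\begin{proof}
Let $\psi\in H^2$ and $\varphi(t)=U_2^*\Phi U_1\psi$. The family $U_2(t)\varphi(s)$
is regular. So $\sup_{t\ge s}|\inp{\varphi(s),\varphi(t)-\varphi(s)}|\to0$, and
\[
\|\varphi(t)-\varphi(s)\|^2=\|\varphi(t)\|^2-\|\varphi(s)\|^2+o(1)
\]
uniformly in $t\ge s$. The bounded function $\|\varphi\|$ therefore converges, and
$\varphi$ is Cauchy.
\end{proof}

\subsection{Existence of the asymptotic velocity}\label{ss:exist}
Let $\psi\in H^2$ and let $r$ be a Yafaev function. By Lemma~\ref{l:conv},
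$U^*h(M_r)U$ converges strongly.

Suppose $\supp\phi$ lies strictly on one side of $\supp h$, and let $h_1'=\phi^2$.
Up to integrable terms, the derivative of $h(M_r)h_1(r(x/t))h(M_r)$ is
\begin{equation}\label{sign}
t^{-1}h(M_r)\,\phi(r)\,(M_r-r)\,\phi(r)\,h(M_r).
\end{equation}
Up to an error this form has a sign, and its modulus dominates
$c_0t^{-1}h\phi^2h$. So it is integrable, and
$\int\|\phi(r)h(M_r)\psi(t)\|^2dt/t<\infty$. It follows that
$\inp{hh_1h}_{\psi(t)}$ converges whenever $\supp h_1'$ lies on one side of
$\supp h$. Taking $h_1=\phi^2$, we get
\begin{equation}\label{disj}
\phi(r(x/t))\,h(M_r)\,\psi(t)\to0 .
\end{equation}

By \eqref{disj} and Proposition~\ref{p:max}, the limit of
$\|\chi_+(\pm M_r/R)\psi(t)\|$ tends to zero as $R\to\infty$. For
$h\in C_c^\infty$ and large $R$, the expectation of $h\chi_+(r/R)h$ also has a
limit, and by Proposition~\ref{p:max} it tends to zero as $R\to\infty$. So the
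distributions of both $M_r$ and $x/t$ are tight as $t\to\infty$.

A fine partition of unity in \eqref{disj} now gives
$(h(M_r)-h(r(x/t)))\psi(t)\to0$. Hence $U^*h(r(x/t))U$ converges strongly. Given
a real adapted $g\in C_c^\infty$, take $r$ from Lemma~\ref{l:adapt}. Then
$r+\epsilon g$ is a Yafaev function for small $\epsilon$, and
$\epsilon g=h(r+\epsilon g)-h(r)$ if $h(s)=s$ on a large interval. So
$U^*g(x/t)U$ converges strongly. By density this holds for all $g\in C_0(\bX)$.
The limit is a representation of $C_0(\bX)$, and it is nondegenerate by
tightness. This proves Theorem~\ref{thm:vel}.\qed

\section{Proof of Theorem \ref{thm:AC}}\label{s:AC}

Since $\sqrt3-1<\mu\le1$, we can choose
\[
\frac2{2+\mu}<\rho<\rho'<\mu,\qquad\kappa=\rho+\rho'-1>\frac13 .
\]
The sets $\bX_a'=\bX_a\setminus\bigcup_{b\not\le a}\bX_b$ partition $\bX$. Fix $a$
and a compact set $Z\subset\bX_a'$. Take an adapted cutoff $g$ equal to $1$ near
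$Z$, and a cutoff $\tilde g$ equal to $1$ near $\supp g$, both supported away from
the planes $\bX_b$ with $b\not\le a$. Put $I_t(x)=\tilde g(x/t)I_a(t,x)$. Let $U_a$
be generated, for $t\ge1$, by
\[
H^a(t)+\tfrac12p_a^2+I_t(x_a).
\]
This dynamics is a tensor product, and
$\partial^\alpha I_t=O(t^{-\mu-|\alpha|})$. So Corollary~\ref{c:H2} and
Section~\ref{s:vel} apply to it, and it has an asymptotic velocity. Steps I and II
below hold for both $U$ and $U_a$.

\Step{I} Take $r$ from Lemma~\ref{l:adapt}, and put $\Gamma=h_1(M_g)h_0(M_r)$.
Here $h_0,h_1\in C_c^\infty$, $h_1(s)=s$ near $[0,1]$, and $h_0=1$ near
$r(\supp g)$. Since $\pm g''\le Cr''$, \eqref{Q} shows that $\bD\Gamma$ is
integrable.

We have $M_g-g(x/t)=\Re(\nabla g\cdot\tilde p)$. So \eqref{Q} and
Subsection~\ref{ss:exist} give $(\Gamma-g(x/t))\psi(t)\to0$ along a sequence of
times. Both terms have Heisenberg limits, so this holds as $t\to\infty$. The same
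is true of $\Gamma^*$. The factor $h_1(M_g)$ localizes to $x/t\in\supp g$. Between
$\Gamma^*$ and $\Gamma$ we may therefore replace the intercluster potential of
$H(t)$ by $I_t(x)$.

\Step{II} Let $r^a$ be the function of Lemma~\ref{l:GY}(ii) on $\bX^a$, with
$r^a=1$ if $\bX^a=\{0\}$. Put $m^a=t^\rho r^a(x^a/t^\rho)$ and $M^a=\bD m^a$. The
two further observables are $RM^a$ with $1\le R\le t^{1-\rho'}$, and $m^a/\ell$
with $\ell\ge t^{\rho'}$. By the choice of $\rho$ and $\rho'$, the remainders in
\eqref{DM} and the force $\nabla I_t$ stay integrable after multiplication by $R$.
Put $B=t^{1-\rho'}M^a$ and
\[
\Phi=\Gamma^*\chi(B)\,\chi\big(m^a/(40t^{\rho'})\big)\,\chi(B)\,\Gamma .
\]
We claim that $\bD\Phi$ is integrable and that
\begin{equation}\label{Phi}
(\Phi-1)\psi(t)\to0\qquad\text{for }\psi\in\ran\one(v^+\in Z).
\end{equation}

By \eqref{chain}, the derivative of $\Gamma^*\chi_+(B)\Gamma$ is nonnegative up to
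integrable terms. This includes the term $(1-\rho')t^{-1}B\chi_+'(B)$. So the
corresponding operators $Q$ are smooth. Next let $\ell$ be a constant multiple
($\geq1$) of $t^{\rho'}+s^2$, where $s\ge0$. Then
\[
\bD(m^a/\ell)=\ell^{-1}\big(t^{\rho'-1}B-\dot\ell\,m^a/\ell\big),\qquad
\dot\ell\ge\rho't^{\rho'-1},
\]
which is negative where $B\le2$ and $m^a/\ell\ge10$. As for \eqref{sign}, the
derivative of
\[
\Psi_\ell=\Gamma^*\chi(B)\,\chi_+\big(m^a/(10\ell)\big)\,\chi(B)\,\Gamma
\]
is nonpositive up to integrable terms, uniformly in $s$. With $\ell=4t^{\rho'}$
this shows that $\bD\Phi$ is integrable.

Let $\psi\in H^2$. With $\ell=t^{\rho'}+s^2$, the operator $\Psi_\ell$ is $o(1)$ at
time $s$. So its expectation stays $o(1)$, as $s\to\infty$, at all later times.
Hence
\[
\chi_+\big(m^a/(40t^{\rho'})\big)\chi(B)\Gamma\psi(t)\to0 .
\]

Now freeze $R=s^{1-\rho'}$. For $t\ge s$ the expectation of
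$\Gamma^*\chi_+(RM^a)\Gamma$ is increasing, up to a term that vanishes as
$s\to\infty$. The proof of \eqref{disj} shows that
$\chi(4Rm^a/t)\chi_+(RM^a)\Gamma\psi(t)\to0$ as $t\to\infty$. Together these give
\[
\limsup_{s\to\infty}\inp{\chi_+(B)}_{\Gamma\psi(s)}
\le C\|\psi\|\,\|\one(\pi^av^+\ne0)\psi\| .
\]
Both conclusions extend to all $\psi\in\vH$. With Step I they give \eqref{Phi}.

\Step{III} The operator $\Phi$ localizes to $|x^a|\le Ct^{\rho'}$. There
$I_t(x)-I_t(x_a)=O(t^{\rho'-1-\mu})$, which is integrable. By Lemma~\ref{l:conv},
$U_a^*\Phi U$ and $U^*\Phi U_a$ converge strongly. By \eqref{Phi} for both
dynamics, $\slim U^*U_a$ exists on the subspace where the asymptotic velocity of
$U_a$ lies in $Z$. It maps that subspace unitarily onto $\ran\one(v^+\in Z)$.

Write $U_a=U^a\otimes U_I$, and let $U_D$ be generated by
$\frac12p_a^2+I_t(tp_a)$. For Schwartz data and for either of $U_I$ and $U_D$, the
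vector $(x_a-tp_a)\varphi(t)$ is $O(t^{1-\mu}\log t)$ in norm. Hence
\[
\|(I_t(x_a)-I_t(tp_a))\varphi(t)\|=O(t^{-2\mu}\log t),
\]
which is integrable. So $\slim U_I^*U_D$ exists and is unitary, and it carries
$p_a$ to the asymptotic velocity of $U_I$. For $p_a\in Z$ the operator $U_D$
differs from $\e^{-\i S_a(t,p_a)}$ by a fixed multiplier.

Let $\vH_0^a$ be the subspace on which $U^a$ has asymptotic velocity zero.
Exhausting $\bX_a'$ by compact sets, we find that the limit defining $\Omega_a^+$
exists on $\vH_0^a\otimes L^2(\bX_a)$ and has range
$\ran\one(v^+\in\bX_a')$.

\Step{IV} It remains to prove $\vH_0^a=\vH_\pp^a$, including the case of one
cluster. Both spaces are tensor products over the clusters, so we may assume there
is only one. Clearly $\vH_\pp\subseteq\ran\one(v^+=0)$.

Conversely, let $v^+\psi=0$. By \eqref{Phi},
$\|\one(|x|\ge Ct^{\rho'})\psi(t)\|\to0$. Define $u\in L^2(\R/\Z;\vH)$ by
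$u(t)=\psi(t)$ for $0\le t<1$. Then
\[
\|\one(|x|\ge s^{\rho''})\e^{-\i s\vP_{\rm per}}u\|\to0\quad\text{as }s\to\infty,
\qquad\text{for all }\rho''>\rho' .
\]
The vectors with this property form a closed subspace invariant under the group.
So it contains $u_I=\one(\vP_{\rm per}\in I)u$, for $I$ as in
Theorem~\ref{thm:MS}. That theorem implies, by Kato smoothness,
\[
\int\|\inp x^{-\sigma}\e^{-\i s\vP_{\rm per}}u_I\|^2ds<\infty\qquad
\text{for }\sigma>\tfrac12 .
\]
Choosing $2\sigma\rho''<1$, we obtain $u_I=0$. Thus the spectral measure of $u$ is
carried by a countable set. Since $\e^{-\i\vP_{\rm per}}u$ corresponds to
$U(1)\psi$, it follows that $\psi\in\vH_\pp$.

By Theorem~\ref{thm:vel}, the projections $\one(v^+\in\bX_a')$ are mutually
orthogonal and sum to the identity. This proves Theorem~\ref{thm:AC}.\qed

\end{document}
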